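\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\pp}{pp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\trdeg}{trdeg}

\title[Transcendence of higher order Painlev\'e equations]
{Transcendence of higher order Painlev\'e equations of type $A^{(1)}_l$ for all parameters}
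\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Noumi--Yamada systems of type $A^{(1)}_l$ are studied for every $l\ge2$ and every value of the parameters. Up to B\"acklund transformations, a solution has less than the full transcendence degree only if it is periodic or has a vanishing component, and the remaining solutions are algebraically independent. This gives the exact set of parameters for which the system is strongly minimal.
\end{abstract}
\maketitle

\section*{Introduction}

Noumi and Yamada \cite{NY} attached to each $l\ge2$ a differential system with affine Weyl group symmetry of type $A^{(1)}_l$, which is $P_{\rm IV}$ for $l=2$ and $P_{\rm V}$ for $l=3$. We decide here which of its solutions are transcendents of the full order, and which algebraic relations hold among these solutions. Neither the parameters nor the solutions are assumed to be generic.

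Put $N=l+1$ and $n=\lfloor l/2\rfloor$, and let $\alpha_j$ $(j\in\BZ/N\BZ)$ be complex parameters with sum $k\ne0$. We use the system in the form of the periodic dressing chain \cite{VS,A}
\begin{equation}\label{chain}
w_j'+w_{j+1}'=w_{j+1}^2-w_j^2+\alpha_j\quad(j\in\BZ/N\BZ),\qquad w_1+\dots+w_N=\frac{kt}2 .
\end{equation}
The unknowns of \cite{NY} are the \emph{components} $f_j=w_j+w_{j+1}$. For even $l$, \eqref{chain} is the system of \cite{NY} up to a translation of $t$. For odd $l$, it is that system with nonzero sums $g_0=f_0+f_2+\cdots$ and $g_1=f_1+f_3+\cdots$, scaled so that $g_0=g_1$, and with $t=2g_0/k$ as the independent variable (see \cite[\S2.2]{T}). In both cases the $w_j$ are polynomials in the $f_j$ and $1/t$, and the system has order $2n$.

For $l=2,3$, the solutions of less than full order were determined by Noumi--Okamoto, Umemura--Watanabe and Watanabe \cite{NO,UW,W}. Nagloo and Pillay \cite{NP1} interpreted these results as strong minimality. Algebraic independence of solutions was proved by Nishioka \cite{Ni} for $P_{\rm I}$, by Nagloo and Pillay \cite{NP2} for $P_{\rm II}$--$P_{\rm V}$ with generic parameters, and by Eagles and Nagloo \cite{EN} for $P_{\rm II}$ with arbitrary parameters. For $l\ge4$, the rational solutions were classified by Matsuda \cite{M} when $l=4,5$, and by G\'omez-Ullate, Grandati and Milson \cite{GGM} when $l$ is even. In higher order one must exclude invariant subvarieties of every dimension, and the method of invariant divisors used for $l=2,3$ does not reach them.

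We carry an invariant subvariety over to the space of monodromy data, and show that its image is tangent to certain explicit vector fields. The passage to monodromy data follows the treatment of $P_{\rm VI}$ by Cantat and Loray \cite{CL}. The vector fields are analogues of the nonlinear exponential tori studied for $P_{\rm V}$ by Klime\v s \cite{Kl} and by Paul and Ramis \cite{PR}. We have to construct them on degenerate strata of the monodromy space as well, since a special subvariety may lie entirely in such a stratum.

The theorems are stated in Section 1. In Section 2 we attach monodromy data to the difference Lax pair of Adler \cite{A}, in the manner of Birkhoff \cite{B} and Krichever \cite{Kr}. Section 3 gives the behavior of the linear problem for large $t$ on every stratum, by the method of Deift and Zhou \cite{DZ}, and Section 4 derives the vector fields from it. We treat a single solution in Section 5 and several solutions in Section 6. Explicit formulas for small $l$ are collected in the Appendix.

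\section{Primitive solutions}

Solutions are taken in differential fields containing $\BC(t)$, where $\BC$ is constant and $t'=1$. After rescaling $t$ and $w$, we assume throughout that $k>0$.

Order $\BC$ lexicographically, by real part and then by imaginary part. We call $\alpha$ \emph{dominant} if $\alpha_j\ge0$ for all $j$. Since $f_j=0$ forces $\alpha_j=0$, the reflection $s_j$ of \cite{NY} is defined on every solution when $\alpha_j\ne0$, and it does not change the field $\BC(t,w)$. Finitely many such reflections make $\alpha$ dominant. The diagram rotation is denoted by $\rho$, so that $(\rho w)_j=w_{j+1}$.

A solution can come from a shorter chain in two ways.
\begin{enumerate}
\item[(a)] If $w_{j+d}=w_j$ for all $j$, where $d$ is a proper divisor of $N$, then $w$ solves the chain of length $d$. It is rational if $d\le2$.
\item[(b)] If $f_j=0$, then deleting $w_j$ and $w_{j+1}=-w_j$ leaves a solution of a chain of length $N-2$, over which $w_j$ satisfies a Riccati equation.
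\end{enumerate}
We call a solution \emph{primitive} if $N\ge3$, $\alpha$ is dominant, and neither (a) nor (b) occurs. Both reductions preserve dominance. Hence every solution is built from a primitive or a rational one by repetitions, Riccati equations and B\"acklund transformations.

\begin{thm}\label{thmA}
Every primitive solution has transcendence degree $2n$ over $\BC(t)$.
\end{thm}

\begin{thm}\label{thmB}
Let $K\supset\BC(t)$ be a differential field, and let $w^{(1)},\dots,w^{(h)}$ be primitive solutions of chains whose lengths and parameters may differ. Suppose that none of them is algebraic over $K$, and that no two of them are related by a power of $\rho$. Then
\[
\trdeg_K K(w^{(1)},\dots,w^{(h)})=2n^{(1)}+\dots+2n^{(h)} .
\]
\end{thm}

The system is \emph{strongly minimal} if every solution has transcendence degree $0$ or $2n$ over every differential field $K\supset\BC(t)$.

\begin{cor}\label{corC}
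Put $q_j=\exp\big(2\pi i(\alpha_1+\dots+\alpha_j)/k\big)$ for $1\le j\le N$. The system \eqref{chain} is strongly minimal if and only if the $q_j$ are distinct and, for each divisor $c$ of $N$ with $1<c\le N/3$, their set is not stable under multiplication by $e^{2\pi i/c}$.
\end{cor}

\begin{proof}
Both conditions are invariant under reflections, so let $\alpha$ be dominant. The condition on the $q_j$ then says that no $\alpha_j$ vanishes and that $\alpha$ has no period $d\mid N$ with $3\le d<N$. If it holds, every solution is primitive or rational, and Theorem \ref{thmB} applies with $h=1$. If it fails, (a) or (b) gives a subsystem of order strictly between $0$ and $2n$.
\end{proof}

\begin{rem}
Theorem \ref{thmB} allows different positive values of $k$, so it also covers the solutions of type (a), each regarded in its minimal period. The relations among the Riccati steps (b) are a question of linear differential Galois theory, which we do not treat.
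\end{rem}

\section{Monodromy data}

In Sections 2 and 3 we scale so that $k=1$. We write $\sigma_1=\smat0110$ and $\sigma_3=\diag(1,-1)$, and \emph{unipotent} always means lower triangular with unit diagonal. Define $\lambda_j$ $(j\in\BZ)$ by $\lambda_{j+1}=\lambda_j-\alpha_j$ and $\sum_{j=1}^N(\lambda_j+\frac12)=0$, and put
\[
L_j=\mat{w_j}{1}{w_j^2+\lambda-\lambda_j}{w_j},\qquad M=L_N\cdots L_1,\qquad
\mathcal U=\mat01{\lambda+w_1^2-w_1'-\lambda_1}0 .
\]
Then $\det L_j=\lambda_j-\lambda$, and \eqref{chain} implies $M'=\mathcal U(\lambda+1)M-M\mathcal U(\lambda)$. In particular
\begin{equation}\label{gauge}
M_{12}'=M_{22}-M_{11}.
\end{equation}
Put $\zeta=e^{i\pi\lambda}$; polynomials in $\zeta$ are regarded as functions of $\lambda$ when we speak of their zeros. Let
\[
\gamma_R=\prod_{j=1}^N\frac{\Gamma(\lambda-\lambda_j)}{\sqrt{2\pi}},\qquad
\gamma_L=\prod_{j=1}^N\frac{\Gamma(1-\lambda+\lambda_j)}{\sqrt{2\pi}},\qquad
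\chi=\frac{\zeta^N}{\gamma_R\gamma_L}=\prod_{j=1}^N(1-\zeta^2e^{-2\pi i\lambda_j}).
\]
Square roots are fixed by $\gamma_R^{1/2}\sim(\lambda/e)^{N\lambda/2}$ and $\gamma_L^{1/2}\sim(-\lambda/e)^{-N\lambda/2}$. We denote by $\cM$ the set of matrix polynomials
\begin{equation}\label{defG}
G(\zeta)=\mat ABCD=I+\dots+\zeta^N\mat0{-i}{-i}s,\qquad
G(-\zeta)=\sigma_3^NG(\zeta)\sigma_3^N,\qquad \det G=\chi .
\end{equation}
Thus $A$ is even, and $s=0$ when $N$ is odd.

A \emph{Jost pair} for $M$ and $G$ at time $t$ is a pair of meromorphic matrices $Y_R,Y_L$ in $\lambda$ such that
\begin{equation}\label{jost}
Y_R(\lambda+1)=M(\lambda)Y_R(\lambda)\sigma_3^N,\qquad Y_L=\zeta^{-N/2}Y_RG,
\end{equation}
and such that $\Phi_R=\gamma_R^{-1/2}Y_R$ and $\Phi_L=\gamma_L^{1/2}Y_L$ have the form
\begin{equation}\label{asy}
\kappa^{-1/2}S(\kappa)\big(I+O(\kappa^{-1})\big)e^{t\kappa\sigma_3},\qquad S(\kappa)=\mat11\kappa{-\kappa},\quad\kappa=\sqrt\lambda,
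\end{equation}
as $\lambda\to\infty$. For $\Phi_R$ this is required in every right half-plane, with $|\arg\lambda|<\pi$. For $\Phi_L$ it is required in every left half-plane, with $0<\arg\lambda<2\pi$. It follows that $Y_L(\lambda+1)=i^{-N}MY_L\sigma_3^N$, that $Y_L$ and $Y_R^{-1}$ are entire, and that $\det\Phi_R=\det\Phi_L=-2$. Moreover $\Phi_L=\Phi_RJ$ with $J=G/\sqrt\chi$.

Let $\Sigma$ be the sector $-\pi/4<\arg t<3\pi/4$. A holomorphic solution \emph{has monodromy} $G$ if Jost pairs with this $G$ exist for all $t$ in some nonempty open subset of $\Sigma$.

\begin{prop}\label{direct}
Fix $t_0>0$. Every solution holomorphic at $t_0$ has a monodromy, which can be chosen to depend holomorphically on the initial value, locally.
\end{prop}

\begin{proof}
Multiplication gives
\[
S^{-1}L_jS=\kappa\sigma_3\Big(I+\frac{w_j}\kappa\sigma_3+\frac{w_j^2-\lambda_j}{2\lambda}(I+\sigma_1)\Big).
\]
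Hence the substitution $\Phi_R=\kappa^{-1/2}SFe^{t\kappa\sigma_3}$ turns the difference equation into
\[
F(\lambda+1)=(I+E)\Delta F(\lambda)\Delta^{-1},\qquad \Delta=\sigma_3^Ne^{t(\sqrt{\lambda+1}-\sqrt\lambda)\sigma_3},
\]
where $E=O(\kappa^{-2})$ is a power series in $1/\kappa$ whose diagonal part is $O(\kappa^{-3})$. As $t\ne0$, the eigenvalues of $\Delta$ are distinct modulo $\kappa^{-2}$. A gauge transformation $I+O(\kappa^{-1})$, polynomial in $1/\kappa$, therefore reduces us to $E=O(\kappa^{-4})$.

We solve for $F$ by iteration in a half-plane $\re\lambda\ge\lambda_*$. Each step consists of scalar equations $y(\lambda+1)\pm y(\lambda)=g(\lambda)$, with $g=O(\kappa^{-4})e^{ct\kappa}$ and $c\in\{0,\pm2\}$. By the residue theorem they are solved, for the two signs respectively, by
\[
y(\lambda+1)=\frac12\int_{\mathbb R}\frac{g(\lambda+\frac12+i\tau)}{\cosh\pi\tau}\,d\tau,\qquad
y(\lambda+1)=\frac\pi2\int^\lambda\!\!\int_{\mathbb R}\frac{g(\mu+\frac12+i\tau)}{\cosh^2\pi\tau}\,d\tau\,d\mu .
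\]
The half-plane is convex in the variable $\kappa$, and we take the outer integral along a straight line in that variable. It starts at $+\infty$ if $c\le0$, and at the vertex $\sqrt{\lambda_*}$ if $c=2$. For $t$ close to $t_0$ this gives $y=O(\kappa^{-2})e^{ct\kappa}$, so the iteration is a contraction when $\lambda_*$ is large. The mirror image of this argument gives $Y_L$; there all the paths start at infinity, in a direction in which $|e^{ct\kappa}|$ does not grow. The difference equations extend $Y_R$, $Y_L$ and their asymptotics.

The matrix $G=\zeta^{N/2}Y_R^{-1}Y_L$ is entire and satisfies $G(\lambda+1)=\sigma_3^NG(\lambda)\sigma_3^N$. In a vertical strip it has the form $e^{-t\kappa\sigma_3}(I+O(\kappa^{-1}))e^{t\kappa\sigma_3}$ near $+i\infty$, and this form multiplied on the right by $-i\zeta^N\sigma_1$ near $-i\infty$. So $G$ is a polynomial in $\zeta$, with leading term as in \eqref{defG} and with unipotent constant term. Multiplying $Y_R$ on the right by this constant term preserves \eqref{asy} and makes $G\in\cM$.

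Finally put $P=Y^{-1}(Y'-\mathcal UY)$ for $Y=Y_R$ and $Y=Y_L$. Then $P(\lambda+1)=\sigma_3^NP(\lambda)\sigma_3^N$. By \eqref{asy}, its diagonal tends to $0$, and its other entries are $O(\kappa^C)e^{\mp2t\kappa}$. Hence $P_L=0$, and $P_R$ is constant. Now $\partial_tG=-P_RG$, and evaluation at $\zeta=0$ gives $P_R=0$. So $G$ does not depend on $t$.
\end{proof}

We shall use two standard facts on Riemann--Hilbert problems normalized by $R(\infty)=I$ (see \cite{Z} and \cite[Chapters 3, 8]{FIKN}). The contour is a finite union of segments, rays and circular arcs. The jump is piecewise analytic, has determinant $1$, is consistent at the nodes, and tends rapidly to $I$ at infinity.
\begin{enumerate}
\item[(RH1)] If the jump is holomorphic in a parameter $t$ and the problem is solvable for one $t$, then it is solvable outside a discrete set, and the solution is meromorphic in $t$.
\item[(RH2)] If the number of pieces is bounded and the jump is $I+O(\varepsilon)$ in $L^2\cap L^\infty$, then for small $\varepsilon$ the problem is solvable, with $R=I+O(\varepsilon)$ at distance at least $1$ from the contour.
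\end{enumerate}
Any bounded solution is a constant matrix times the normalized one.

Besides $\rho$, the chain has the symmetry $(\theta w)_j(it)=i\,w_{1-j}(t)$, which sends $\alpha_j$ to $\alpha_{-j}$. For $G\in\cM$ put $\Omega=\smat10{-is}1$ and
\[
\rho G=\sigma_3\,G(e^{-i\pi/N}\zeta)\,\sigma_3,\qquad \theta G=-i\zeta^N\adj\big(\Omega\,G(1/\zeta)\big)\sigma_1 .
\]
Both again have the form \eqref{defG}, and $\theta$ preserves $s$. Write $A_j$ for the $(1,1)$ entry of $\theta^jG$, and $P^*=\zeta^NP(1/\zeta)$. One computes
\begin{equation}\label{theta}
A_1=iB^*,\qquad A_{-1}=iC^*,\qquad A_2=D-isB,\qquad \theta^2G=VGV^{-1}\quad(V=\sigma_1\Omega).
\end{equation}

\begin{prop}\label{inverse}
Let $w$ have dominant parameters, no zero component, and monodromy $G$.
\begin{enumerate}
\item $\rho w$ has monodromy $\rho G$.
\item $w$ extends meromorphically to $\Sigma$, and Jost pairs with the same $G$ exist outside a discrete subset of $\Sigma$.
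\item The entries of $G$ have no common zero. Among such solutions, $G$ determines $\alpha$ and $w$.
\item $\theta^{\pm1}w$ has monodromy $\theta^{\pm1}G$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The new Jost pair is $(L_1Y_R\sigma_3,\,-iL_1Y_L\sigma_3)$, evaluated at $\lambda-1/N$.

By (1) we may assume $\re\alpha_0>0$ for the rest of the proof. Then there is a real $x$ with
\begin{equation}\label{sep}
\re\lambda_j<x<\re\lambda_j+1\qquad(1\le j\le N).
\end{equation}
Equal numbers among $\lambda_1,\dots,\lambda_N$ are consecutive, and $L_j(\lambda_j)={}^t(1,w_j)\,(w_j,1)$. As no $f_j$ vanishes, $(L_N\cdots L_p)(\lambda_j)\ne0$ for all $p$ and $j$. In particular $M(\lambda_1)$ has the same kernel as $L_1(\lambda_1)$, which determines $w_1$. Dividing by $L_1$ and continuing, we recover $w$ rationally from $M$.

(2) By \eqref{sep}, $\Phi_R$ is holomorphic to the right of the line $\re\lambda=x$, and $\Phi_L$ to its left. Outside a large disc, multiply them on the right by the inverse of $\kappa^{-1/2}Se^{t\kappa\sigma_3}$. We obtain a bounded solution of a Riemann--Hilbert problem on the line and a circle, whose value $Q$ at infinity is unipotent by \eqref{asy}. The jump depends only on $G$ and $t$. On the two rays it differs from $I$ by terms of size $\kappa^Ce^{C|\kappa|-\pi|\im\lambda|}$ and, on the lower ray, by a term of size $s\kappa e^{-2t\kappa}$. These decay rapidly for all $t\in\Sigma$. By (RH1) the normalized solution, and with it $Q^{-1}MQ$, extends meromorphically to $\Sigma$. Equation \eqref{gauge} determines $Q$ from $Q^{-1}MQ$. So $Q$, $M$, $w$ and the Jost pair extend as well.

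(3) A common zero is congruent modulo $1$ to some $\lambda_j$, $1\le j\le N$. But $G(\lambda_j)$ is a nonzero multiple of $\sigma_3^NY_R(\lambda_j+1)^{-1}M(\lambda_j)Y_L(\lambda_j)$, and the outer factors are invertible by \eqref{sep}. Next, $(\lambda_j)_{j\in\BZ}$ is a weakly decreasing enumeration of the zeros of $\det G$. This determines it up to a shift of indices, which the normalization fixes. Finally $G$ determines $M$, by the proof of (2), and hence $w$.

(4) Let $|\arg t|<\pi/4$ and $O=\diag(1,-i)$. The matrix $M$ of $\theta w$ at time $it$ is $i^NO\adj M(-\lambda-1)\,O^{-1}$. For such $t$, the matrix $Y_R\Omega^{-1}$ has the same asymptotics as $Y_R$. Suitable constant multiples of
\[
\gamma_L(-\lambda)\,OY_L(-\lambda),\qquad \gamma_R(-\lambda)^{-1}OY_R(-\lambda)\Omega^{-1}\sigma_1
\]
then form a Jost pair for $\theta w$ and $\theta G$. For $\theta^{-1}$, start at a time $it$ with $|\arg t|<\pi/4$, which (2) allows, and read these formulas backwards.
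\end{proof}

\section{Behavior for large time}

Let $G\in\cM$ satisfy $\deg A=2r>0$, and put $m=N-2r$. Choose a line $\re\lambda=x$ containing no zero of $A\chi$. We call a pole of $\gamma_R$ to its right, or a pole of $\gamma_L$ to its left, \emph{misplaced}. There are finitely many misplaced points, and we assume that $A$ vanishes at none of them. Let $a_1,\dots,a_r$ be the zeros of $A$ with $x-1<\re\lambda<x$, and put
\[
\ell=m\lambda+\sum_{\mu=1}^r(2a_\mu+1),\qquad \ell_0=\re\ell(x),\qquad z=\frac t{\sqrt m},\qquad\omega=\frac t{2m},\qquad Z=\omega^{-1/2}S(\omega).
\]
The leading coefficient of $A$ is then $\zeta^me^{-i\pi\ell}$. We set
\begin{gather*}
H_R=m^{\ell/2}\gamma_R^{1/2}\prod_\mu\frac{\sqrt{2\pi}}{\Gamma(\lambda-a_\mu)},\qquad
H_L=m^{-\ell/2}\gamma_L^{1/2}\prod_\mu\frac{\sqrt{2\pi}}{\Gamma(1-\lambda+a_\mu)},\\
e_R=e^{z^2/4}z^\ell/H_R,\qquad e_L=e^{z^2/4}z^\ell e^{-i\pi\ell/2}H_L .
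\end{gather*}
The reflection formula gives $J_{11}=e_L/e_R$. We let $t\to\infty$ in a region
\begin{equation}\label{region}
0<\arg z<\pi/2,\qquad \re z^2+4\ell_0\log|z|=O(1).
\end{equation}

\begin{prop}\label{large}
There is an $\epsilon>0$ with the following property. For large $t$ in \eqref{region}, every Jost pair with monodromy $G$ satisfies
\[
\Phi_R=QZ\big(I+O(|t|^{-\epsilon})\big)e_R^{\sigma_3},\qquad
\Phi_L=QZ\big(I+O(|t|^{-\epsilon})\big)e_L^{\sigma_3},
\]
where $Q$ is unipotent and independent of $\lambda$. The formulas hold on compact sets lying far enough to the right and to the left, respectively. With $x$ and $\ell_0$ kept fixed, they are uniform for nearby $G$ having the same $r$.
\end{prop}

We compare the Jost pair with the parabolic cylinder function $U(\ell,z)$. Put $H^0_{R}=(\Gamma(\frac12+\ell)/\sqrt{2\pi})^{1/2}$ and $H^0_{L}=(\Gamma(\frac12-\ell)/\sqrt{2\pi})^{1/2}$. Stirling's formula gives $H_R/H_R^0=1+O(1/\lambda)$ on the right, and $H_L/H_L^0=1+O(1/\lambda)$ on the left. Let $\Phi_R^0$ and $\Phi_L^0$ have the first rows
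\[
\sqrt2\,m^{1/4}H_R^0\,\big(U(\ell,-z),\,U(\ell,z)\big),\qquad
\sqrt2\,m^{1/4}e^{-i\pi/4}H_L^0\,\big(U(-\ell,-iz),\,U(-\ell,iz)\big),
\]
and let their second rows be the $t$-derivatives of these. We need the following classical facts (\cite[\S8.4]{E}, \cite[\S\S12.2, 12.9]{DLMF}). For fixed $t$, the matrices $\Phi_R^0,\Phi_L^0$ have the asymptotics \eqref{asy}. They satisfy $\Phi_L^0=\Phi_R^0J^0$, where
\[
J^0=(1+e^{2\pi i\ell})^{-1/2}\mat1{-ie^{i\pi\ell}}{-ie^{i\pi\ell}}1 .
\]
For $|\arg z|\le\pi/3$ and $|\ell|\le|z|$ one has, with the corresponding formula for the derivative,
\begin{equation}\label{weber}
U(\ell,z)=e^{-z^2/4}z^{-\ell-1/2}\Big(1+O\big((1+|\ell|)^2|z|^{-2}\big)\Big).
\end{equation}

On the line $\re\lambda=x$ write $y=\im\lambda$ and $v=\im\ell=my+O(1)$. The sign $\lesssim$ denotes an inequality up to a factor $C|z|^Ce^{C\sqrt{|v|}}$.

\begin{lem}\label{rays}
For $\re\lambda=x$, $|y|$ large and $t$ in \eqref{region}, we have
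\[
\|\Phi_R^0\,(J-J^0)\,(\Phi_L^0)^{-1}\|\lesssim e^{-c|y|}+e^{-c|z|\sqrt{|y|}}\qquad\text{with }c>0 .
\]
\end{lem}

\begin{proof}
Let $p_1,p_2$ be the norms of the columns of $\Phi_R^0$, and $p_1',p_2'$ those of $\Phi_L^0$. We claim that all four are $\lesssim1$ for $v>0$, and that for $v<0$
\begin{equation}\label{pbounds}
p_1,\,p_2'\lesssim e^{\pi|v|/2},\qquad p_2,\,p_1'\lesssim e^{-c|v|}+e^{-c|z|\sqrt{|v|}},\qquad p_1p_2,\ p_1'p_2'\lesssim1 .
\end{equation}
The substitution $(\ell,z)\mapsto(-\bar\ell,i\bar z)$ and complex conjugation reduce the primed bounds to the others. The recurrence $\ell\mapsto\ell+1$ changes $p_1,p_2$ by polynomially bounded factors, so we may assume $\re\ell\ge0$. Note that $\re z^2=O(\log|z|)$ and $1/|H_R^0|\lesssim e^{\pi|v|/4}$. We use
\[
\Gamma(\tfrac12+\ell)\,U(\ell,\pm z)=e^{-z^2/4}\int_0^\infty\tau^{\ell-1/2}e^{\mp z\tau-\tau^2/2}\,d\tau
\]
and its derivative in $z$. Integrate along $\arg\tau=\pi/4$ up to $|\tau|=C(|z|+\sqrt{|v|})$, and from there horizontally, where the integrand decreases exponentially. The integral is $\lesssim e^{-\pi v/4}$. This proves the claim for $v>0$ and the first bound in \eqref{pbounds}.

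For $v<0$ and the upper sign, follow instead $\arg\tau=-3\pi/8$ up to $|\tau|=\sqrt{|v|}/2$, then the circle to $\arg\tau=-\pi/4$, and continue along this ray and horizontally as before. At the points with $\arg\tau=-\pi/4-\psi$, the integrand is $\lesssim|\tau|^{\re\ell-1/2}\exp(-\pi|v|/4-3\psi|v|/4-|z\tau|/2)$. This gives the second bound.

For the third bound we use Mehler's formula for the Green function,
\[
\Gamma(\tfrac12+\ell)\,U(\ell,z)U(\ell,-z)=\int_0^\infty\frac{e^{-(\ell+1/2)\tau-\frac12z^2\tanh(\tau/2)}}{\sqrt{1-e^{-2\tau}}}\,d\tau .
\]
This function and its first two $z$-derivatives are $O(|z|^C)$. Together with the Wronskian and Weber's equation, they control every product of an entry of the first column with an entry of the second.

The norm in the lemma is at most $C\sum|E_{ab}|\,p_a\,p'_{3-b}$, where $E=J-J^0$. For $y>0$ we have $E=O(e^{-\pi y})$, and we are done. For $y<0$, the leading coefficients of $G$ give
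\[
E_{11}=O(e^{-\pi|v|-2\pi|y|}),\qquad E_{12},E_{21}=O(e^{-2\pi|y|}),\qquad E_{22}=O(1).
\]
From $\Phi_L^0=\Phi_R^0J^0$ we get $p_1'\lesssim e^{-\pi|v|}p_1+p_2$ and $p_2\lesssim p_1'+e^{-\pi|v|}p_2'$. Hence $p_1p_1'\lesssim1$ and $p_2p_2'\lesssim1$, and the lemma follows from \eqref{pbounds}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{large}]
Put $X_R=\Phi_Re_R^{-\sigma_3}$ and $X_L=\Phi_Le_L^{-\sigma_3}$; the square roots cancel in these products. Let $X_0$ have the first column of $X_L$ and the second column of $X_R$. Since $Y_L$ and $Y_R/\gamma_R$ are entire, $X_0$ is holomorphic away from the zeros of $A$. Away from the misplaced points, $X_R$ is holomorphic to the right of the line and $X_L$ to its left. From $J_{11}=e_L/e_R$ we obtain
\begin{equation}\label{lens}
X_0=X_R\mat10{c_-}1=X_L\mat1{-c_+}01,\qquad c_-=e_R^{-2}\frac CA,\quad c_+=e_L^2\frac BA .
\end{equation}
A superscript $0$ denotes the same objects formed from $\Phi^0$, $H^0$ and $J^0$.

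Let $\mathcal D$ be the union of the strip $|\re\lambda-x|<\delta$ and the discs of radius $\delta$ about the misplaced points. We take $\delta$ so small that the closures of these sets are disjoint, contain no zero of $A$, and contain no zero of $\chi$ other than the centers. We let $G$ vary so little that this persists and that $|\re\ell(x)-\ell_0|<m\delta/2$. Let $\Lambda=|t|^{\epsilon_0}$, where $\epsilon_0>0$ is small, and define
\[
R=\begin{cases}
Z^{-1}X_0&\text{in $\mathcal D$, for $|\lambda|<\Lambda$},\\
Z^{-1}X_R,\quad Z^{-1}X_L&\text{in the rest of $|\lambda|<\Lambda$},\\
Z^{-1}\Phi_R(\Phi_R^0)^{-1}Z,\quad Z^{-1}\Phi_L(\Phi_L^0)^{-1}Z&\text{for $|\lambda|>\Lambda$}.
\end{cases}
\]
In the last two lines, the first formula is used to the right of $\re\lambda=x$ and the second to its left. We estimate the jumps of $R$ on the right; the left is symmetric.

On the two vertical rays, Lemma \ref{rays} shows that the jump is $I+O(|t|^{-1})$ in $L^2\cap L^\infty$.

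For $|\lambda|\le\Lambda$ and $\re\lambda\ge x$, away from the misplaced points, Stirling's formula and \eqref{region} give
\begin{equation}\label{eR}
|e_R^{-2}|\le C\Lambda^C\,(C\Lambda/|z|^2)^{\re\ell-\ell_0}\,e^{\pi(v-|v|)/2},\qquad v=\im\ell .
\end{equation}
The same bound holds for $(e_R^0)^{-2}$ on $|\lambda|=\Lambda$. Away from the zeros of $A$, both $C/A$ and $e^{i\pi\ell}$ are $O(e^{\pi(|v|-v)/2})$. For $\re\lambda\ge x+\delta$ we have $\re\ell-\ell_0\ge m\delta/2$. So if $\epsilon_0$ is small, $c_-$ is $O(|t|^{-m\delta/2})$ on the right boundary of $\mathcal D$, in $L^2\cap L^\infty$. By \eqref{lens} this bounds the jump there. Likewise $c_-^0=O(|t|^{-m\delta/2})$ on the part of the circle to the right of the strip.

On that part of the circle the jump is
\[
(H_R^0/H_R)^{\sigma_3}\mat10{c_-^0}1(X_0^0)^{-1}Z .
\]
The first factor is $I+O(1/\Lambda)$, and $X_0^0=Z(I+O(\Lambda^2/|z|^2))$ by \eqref{weber}. On the arcs inside the strip the jump has the same form, with $c_-^0$ replaced by $-(e_R^0)^{-2}(C/A+ie^{i\pi\ell})$. Now $C/A+ie^{i\pi\ell}$ is $O(e^{-\pi y})$ for $y>0$ and $O(e^{\pi|v|-2\pi|y|})$ for $y<0$. By \eqref{eR} this entry is $O(|z|^Ce^{-\pi|y|})$, and $|y|\ge\Lambda/2$ on these arcs.

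Thus the whole jump is $I+O(|t|^{-\epsilon})$ in $L^2\cap L^\infty$ for some $\epsilon>0$. By \eqref{asy}, $R$ is bounded and $ZR(\infty)Z^{-1}$ is unipotent. We conclude by (RH2).
\end{proof}

\section{Invariant vector fields}

Let $w^{(1)},\dots,w^{(h)}$ be solutions with dominant parameters and no zero component, and let $d$ be their joint transcendence degree over $\BC(t)$. The Zariski closure $\cV$ over $\BC$ of $(t,w^{(1)},\dots,w^{(h)})$ is irreducible, has dimension $d+1$, and is invariant under the flow.

Take a small smooth open piece of a general fiber $t=t_0>0$ of $\cV$, on which no component vanishes. The solutions starting there fill an open subset of $\cV$. By Propositions \ref{direct} and \ref{inverse}(3), after shrinking the piece, their monodromy data form a connected complex manifold
\[
W\subset\cM^{(1)}\times\dots\times\cM^{(h)},\qquad\dim W=d .
\]
Here the $j$-th monodromy is taken in the time $\sqrt{k^{(j)}}\,t$. Each point of $W$ is the monodromy of a solution lying on $\cV$. By Proposition \ref{inverse}, this situation is preserved if we apply $\rho$ to one factor, or $\theta^{\pm1}$ to all factors. We shrink $W$ freely. In particular the polynomials considered have constant degrees and constant multiplicities of zeros, and the maps considered have constant rank.

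Assume that in each factor
\begin{equation}\label{stratum}
\deg A=2r>0,\qquad\zeta^m\text{ divides $B$ and $C$},\qquad m=N-2r .
\end{equation}
Let $a=(a_\mu)$ list the distinct zeros modulo $1$ of $A$ in all the factors, and let $o_\mu$ be their multiplicities. Then $B/\zeta^m$ and $C/\zeta^m$ are polynomials of degree $r$ in $\zeta^2$ with leading coefficient $-i$. So $a$ and the principal parts $\pp_\mu(B/A)$, $\pp_\mu(C/A)$ at $a_\mu$ give an embedding of $W$.

For a vector $\xi=(\xi_\mu)$, let $e^\xi$ act on these data by fixing $a$ and multiplying $\pp_\mu(B/A)$ by $e^{\xi_\mu}$ and $\pp_\mu(C/A)$ by $e^{-\xi_\mu}$. Let $X_\xi$ be the corresponding vector field. We define a vector $\mathbf k$ and an invertible integer matrix $\cL$ by
\[
\mathbf k_\mu=k/m,\qquad(\cL\eta)_\mu=m\eta_\mu+2\sum_\nu o_\nu\eta_\nu ,
\]
where $k$, $m$ and the sum refer to the factor to which $a_\mu$ belongs.

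\begin{prop}\label{tori}
Assume \eqref{stratum}, and assume either that $h=1$ or that $A$ is prime to $\chi$ in each factor. Let $G_0\in W$ and $T_a=da(T_{G_0}W)$. Let $\Xi$ be the smallest subspace defined over $\mathbb Q$ that contains $\mathbf k$ and $\cL T_a$. Then $X_\xi$ is tangent to $W$ at $G_0$ for every $\xi\in\Xi$.
\end{prop}

\begin{proof}
\emph{Choice of a path.} The rotation $\rho$ translates the zeros and changes the signs of $B$ and $C$, so it does not affect the assertion. If $h=1$, we arrange that $\re\alpha_0>0$ and take a line as in \eqref{sep} avoiding the zeros of $A$; then no point is misplaced. In the other case every line avoiding the zeros of $A\chi$ is allowed. For all but countably many real $\varkappa$, each factor has such a line with $\ell_0\equiv\varkappa k/m\pmod1$. A rotation adds $1/N$ to $x$ and to the zeros, hence adds $1$ to $\ell_0$. So in both cases we may assume $\ell_0=\varkappa k/m$ in every factor, with a common $\varkappa$. Proposition \ref{large} then applies to all factors at once, with $z=t\sqrt{k/m}$, in the region $0<\arg t<\pi/2$, $\re t^2+4\varkappa\log|t|=O(1)$.

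\emph{Algebraic approximations to the monodromy data.} In one factor, let $p,p'$ be large multiples of $4$, and put
\[
T=M(\lambda+p-1)\cdots M(\lambda-p'),\qquad e_+=e_R(\lambda+p),\qquad e_-=e_L(\lambda-p').
\]
By \eqref{jost}, near the $a_\mu$ the matrix $T$ is a holomorphic unit times $\Phi_R(\lambda+p)\,G\,\Phi_L(\lambda-p')^{-1}$. There $|e_+|=|t|^{mp+O(1)}$ and $|e_-|=|t|^{-mp'+O(1)}$. For $p\gg p'\gg0$, Proposition \ref{large} shows that $T$ is a scalar unit times
\[
QZ\,\big(I+O(|t|^{-\epsilon})\big)\left[\mat A000+e_-^2\left(\mat0B00+O(|t|^{-1})\right)\right]\big(I+O(|t|^{-\epsilon})\big)\,(QZ)^{-1},
\]
with $e_-^2=O(|t|^{-1})$ and with error terms holomorphic in $\lambda$. Conjugation by $Q$ changes neither the trace nor the $(1,2)$ entry. Hence $\tr T$ is a unit times $A+O(|t|^{-1})$, and
\[
\frac{2\omega\,T_{12}}{\tr T}=(\text{holomorphic})-e_-^2\,\frac{B+O(|t|^{-\epsilon})}{A+O(|t|^{-1})} .
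\]
So $\tr T$ has $o_\mu$ zeros near $a_\mu$, and their mean is $\tilde a_\mu=a_\mu+O(|t|^{-1})$. For $0\le j<o_\mu$, let $\beta_{\mu j}$ be the sum of the residues of $-(\lambda-\tilde a_\mu)^j\,2\omega T_{12}/\tr T$ at these zeros. We regard $\beta_\mu=\sum_j\beta_{\mu j}\varepsilon^{-j-1}$ as a principal part in the variable $\varepsilon=\lambda-a_\mu$. Integration over the circle $|\varepsilon|=1/\log|t|$ gives
\begin{equation}\label{beta}
\beta_\mu=\pp_\mu(e_-^2B/A)+O\big(|t|^{-\epsilon/2}|e_-(a_\mu)|^2\big).
\end{equation}
A second product with $p'\gg p\gg0$ gives in the same way a principal part $\beta'_\mu$ which approximates $\pp_\mu(e_+^{-2}C/A)$.

The quantities $\tilde a,\beta,\beta'$ are obtained from $(t,w)$ by rational operations and by selecting zeros of polynomials. Therefore all the points $(t,\tilde a,\beta,\beta')$ arising from $W$ lie on one algebraic set $\mathcal Y$ with $\dim\mathcal Y\le d+1$.

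\emph{Passage to the limit.} Let $t_*$ run through a sequence tending to infinity in our region. Let $e_{\pm,*}(\varepsilon)$ be the value of $e_\pm$ for $t=t_*$, $G=G_0$ and $\lambda=a_\mu(G_0)+\varepsilon$. Consider the invertible affine maps
\[
g_*:(t,\tilde a,\beta,\beta')\longmapsto\Big(t_*(t-t_*),\ \log|t_*|\,\big(\tilde a-a(G_0)\big),\ \pp(e_{-,*}^{-2}\beta),\ \pp(e_{+,*}^{2}\beta')\Big).
\]
The projection of $g_*\mathcal Y$ to any $d+2$ coordinates satisfies a nonzero polynomial equation of bounded degree. Normalize these equations and pass to a subsequence along which they converge. Then all limits of points of the sets $g_*\mathcal Y$ lie on an algebraic set $\mathcal Y_\infty$ of dimension at most $d+1$.

Let $F$ be the fiber of $a$ through $G_0$, of dimension $d-\dim T_a$. Given $c\in\BC$, $\eta\in T_a$ and $G\in F$, choose points $G_*\to G$ of $W$ and times $t$ with
\[
a(G_*)=a(G_0)+\frac{\eta+o(1)}{\log|t_*|},\qquad t=t_*+\frac{c+o(1)}{t_*}.
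\]
We choose $t$ outside the discrete sets of Proposition \ref{inverse}(2). Now
\[
e_-(a_\mu+\varepsilon)^2=e^{z^2/2}z^{2\ell(a_\mu)+2m(\varepsilon-p')}\times(\text{a unit in $(\varepsilon,a)$ independent of $t$}),
\]
and the differential of $\ell(a_\mu)$ as a function of $a$ is $(\cL\,da)_\mu$. So $e_-^2/e_{-,*}^2$ tends to $e^{\xi_\mu}$ uniformly for small $\varepsilon$, where $\xi=c\mathbf k+2\cL\eta$. Similarly $e_{+,*}^2/e_+^2$ tends to $e^{-\xi_\mu}$. The maps $g_*$ enlarge the relative errors in \eqref{beta} only by powers of $\log|t|$. We obtain
\[
(c,\ \eta,\ e^{c\mathbf k+2\cL\eta}\cdot G)\in\mathcal Y_\infty\qquad(c\in\BC,\ \eta\in T_a,\ G\in F),
\]
where $G$ stands for its principal parts.

Evaluate an equation of $\mathcal Y_\infty$ at $(c,\eta,e^\xi\cdot G)$ with $\xi\in\Xi$. The result has the form $\sum P_\psi(c,\eta,G)e^{\psi(\xi)}$, where the $\psi$ are distinct restrictions to $\Xi$ of integral linear forms. By the minimality of $\Xi$, they remain distinct on $\BC\mathbf k+\cL T_a$. Distinct exponentials are linearly independent over the polynomials in $(c,\eta)$, so every $P_\psi$ vanishes. Hence $\mathcal Y_\infty$ contains $\BC\times T_a\times e^\Xi\cdot F$. As $\dim\mathcal Y_\infty\le1+\dim T_a+\dim F$, the orbits of $e^\Xi$ must be tangent to $F$.
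\end{proof}

Let $b$ list the distinct zeros modulo $1$ of $B$ in all the factors, and put $T_b=db(T_{G_0}W)$.

\begin{cor}\label{split}
Suppose that $W$ and $\theta W$ both satisfy \eqref{stratum} with the same values of $r$, and that on both of them $A$ is prime to $\chi$ in each factor. Then $(da,db)$ is an isomorphism $T_{G_0}W\to T_a\oplus T_b$, and
\[
T_{G_0}W\cap\ker da=\{X_\xi:\xi\in\cL T_a\},\qquad\mathbf k\in\cL T_a .
\]
The subspaces $T_a$ and $T_b$ are defined over $\mathbb Q$, hence independent of $G_0$, and $d=2\dim T_a$.
\end{cor}

\begin{proof}
Since $AD-BC=\chi$, the polynomial $A$ is prime to $B$. So $\xi\mapsto X_\xi$ is injective. Moreover $A$ and $B$ determine $C$ modulo $A$, and hence determine $G$; thus $(da,db)$ is injective on $T=T_{G_0}W$. Proposition \ref{tori} gives $\dim(T\cap\ker da)\ge\dim\Xi\ge\dim T_a$. Applied to $\theta W$, it gives $\dim(T\cap\ker db)\ge\dim T_b$ by \eqref{theta}. Therefore
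\[
d\ge\dim(T\cap\ker da)+\dim(T\cap\ker db)\ge\dim T_a+\dim T_b\ge d .
\]
Equality holds throughout. In particular $\Xi=\cL T_a$, and likewise for $b$.
\end{proof}

\section{Transcendence degree}

In this section we prove Theorem \ref{thmA}. Let $h=1$ and let $w$ be primitive. Let $2r$ be the largest degree attained on $W$ by any of the polynomials $A_j$ $(j\in\BZ)$, and put $m=N-2r$. After applying a power of $\theta$, we may assume that $\deg A=2r$. By \eqref{theta}, $\zeta^m$ divides $B$ and $C$ on every $\theta^jW$.

Suppose that $r>0$, and let $u$ be the leading coefficient of $A$. Proposition \ref{tori} shows that $X=uX_{(1,\dots,1)}$ is tangent to $W$. This field fixes $A$, and satisfies $XB\equiv uB$ and $XC\equiv-uC$ modulo $A$. Together with \eqref{stratum} and $\det G=\chi$, this gives
\begin{equation}\label{X}
XA=0,\qquad XB=uB+i\zeta^mA,\qquad XC=-uC-i\zeta^mA,\qquad XD=i\zeta^m(C-B).
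\end{equation}
In terms of the matrix units $E_{ab}$,
\begin{equation}\label{lax}
XG=PG+GP',\qquad P=\tfrac u2\sigma_3-i\zeta^mE_{21},\quad P'=-\tfrac u2\sigma_3+i\zeta^mE_{12}.
\end{equation}

\begin{lem}\label{fields}
Suppose that $r>0$. Then every $A_j$ has degree $2r$ and has no zero that is constant on $W$. There are three vector fields tangent to $W$ of the form $XG=PG+GP'$, where $P$ and $P'$ are traceless and linear in $\zeta^m$. The coefficients of $\zeta^m$ in the three matrices $P$ are nonzero nilpotent matrices with kernels spanned by ${}^t(0,1)$, ${}^t(1,0)$ and ${}^t(1,is)$.
\end{lem}

\begin{proof}
By \eqref{X}, the coefficient of $\zeta^m$ in $B$ cannot vanish identically on $W$, and neither can that in $C$. So $A_1$ and $A_{-1}$ have degree $2r$. By induction every $A_j$ has degree $2r$, and \eqref{X} is available on every $\theta^jW$.

Equation \eqref{X} also shows that a constant zero of $B$ or of $C$ is a zero of $A$. So if $A_j$ vanishes at a constant point $\zeta_0\ne0$, then $A_{j\pm1}$ vanish at $1/\zeta_0$. By \eqref{theta}, all the entries of $G$ would then have a common zero, contrary to Proposition \ref{inverse}(3).

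The three fields are \eqref{lax} on $W$, $\theta^{-2}W$ and $\theta^2W$, carried back by $\theta^2G=VGV^{-1}$. The derivative of $V$ contributes only traceless terms independent of $\zeta$. The kernels are those of $E_{21}$, $VE_{21}V^{-1}$ and $V^{-1}E_{21}V$.
\end{proof}

\begin{lem}\label{period}
If $N$ is odd, then $m=1$. If $N$ is even, then $m=2$, and $s$ does not vanish identically on $W$.
\end{lem}

\begin{proof}
Define $G^\sharp=\sigma_3G(e^{-i\pi/m}\zeta)\sigma_3$ if $s\equiv0$ on $W$, and $G^\sharp=G(e^{-2\pi i/m}\zeta)$ otherwise. We claim that $G^\sharp=G$. If $r=0$, then by \eqref{theta} $G$ consists only of the two terms displayed in \eqref{defG}, and the claim is clear.

Let $r>0$. The matrices $P,P'$ of the first two fields in Lemma \ref{fields} are fixed by the operation $\sharp$; note that $V=\sigma_1$ when $s\equiv0$. Hence $G^\sharp$ satisfies the same equations as $G$. The traceless part $F$ of $G^\sharp\adj G$ therefore satisfies $XF=[P,F]$ for both fields. Suppose that $F\not\equiv0$, and consider its coefficient of highest degree in $\zeta$. The left side does not raise the degree, so this coefficient commutes with $E_{21}$ and with $E_{12}$. Being traceless, it is zero, which is a contradiction. So $G^\sharp$ is a scalar rational multiple of $G$. The entries of $G$ have no common zero, and neither have those of $G^\sharp$. Hence the multiple is constant, and it equals $1$ at $\zeta=0$.

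Now compare the coefficients of $\zeta^N$ in $G^\sharp=G$. If $s\equiv0$, then $c=N/m$ is an odd integer. Otherwise $N$ and $m$ are even, and $c=2N/m$ is an even integer. In both cases $G^\sharp=\rho^cG$. By Proposition \ref{inverse}, the solutions belonging to $W$ have period $c$, and so $w$ has period $c$. Since $w$ is primitive, $c=N$.
\end{proof}

As $N\ge3$, we now have $r=n>0$. To bound $d$ from below we let the three fields generate the nilpotent part of a loop algebra, as the screening operators do in Toda theory \cite{FF}.

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $\mathfrak b$ be the Lie algebra of traceless matrix polynomials with $P(-\zeta)=\sigma_3^NP(\zeta)\sigma_3^N$, and let $\mathfrak n\subset\mathfrak b$ consist of those vanishing at $\zeta=0$. If $N$ is odd, $\mathfrak n$ has codimension $1$ and is generated by $\zeta E_{12}$ and $\zeta E_{21}$. If $N$ is even, it has codimension $3$ and is generated by $\zeta^2\mathfrak{sl}_2$.

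Call a holomorphic map $P:W\to\mathfrak b$ of bounded degree \emph{admissible} if $XG=PG+GP'$ for some vector field $X$ tangent to $W$ and some map $P':W\to\mathfrak b$. The admissible maps form a module over the holomorphic functions. By Lemmas \ref{fields} and \ref{period}, each of the above generators is the leading term of an admissible map. For even $N$ we use here that three nilpotent matrices with distinct kernels span $\mathfrak{sl}_2$.

If $P_1,P_2$ are admissible with fields $X_1,X_2$, then $X_1P_2-X_2P_1+[P_2,P_1]$ is admissible with field $[X_1,X_2]$. By induction on the degree, every homogeneous element of $\mathfrak n$ is the leading term of an admissible map. So at a point $G\in W$, the values of admissible maps form a subspace of $\mathfrak b$ of codimension at most $1$ for odd $N$, and at most $3$ for even $N$.

For an admissible map we have $\adj G\cdot XG\equiv\adj G\cdot PG\pmod\chi$. The linear map $P\mapsto\adj G\cdot PG\bmod\chi$ has rank at least $N$ on $\mathfrak b$. Indeed, choose one root from each pair $\pm\zeta_0$ of roots of $\chi$; their multiplicities add up to $N$. The jets of $P$ at these points can be prescribed arbitrarily. At each of them $G$ has the Smith form $\diag(1,\chi)$, by Proposition \ref{inverse}(3). In the corresponding bases, the map reads off the $(2,1)$ entry of $P$ modulo $\chi$.

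It follows that $d\ge N-1=2n$ for odd $N$, and that $d\ge N-3=2n-1$ for even $N$. By Lemma \ref{fields}, Corollary \ref{split} applies to $W$, so $d$ is even. Hence $d=2n$.
\end{proof}

\section{Algebraic independence}

For a primitive solution, Section 5 and Corollary \ref{split} show that $(A,B)$ is an immersion of the $2n$-dimensional manifold $W$ into a space of dimension $2n$. So, after shrinking, $A$ and $B$ each have $n$ simple zeros modulo $1$, and $(a,b)$ are local coordinates on $W$. Define a matrix $\Pi(a,b)$ by $X_\xi b=\Pi\xi$. With $x_\mu=e^{2\pi ia_\mu}$ and $y_\nu=e^{2\pi ib_\nu}$, Lagrange interpolation gives
\begin{equation}\label{Pi}
2\pi i\,\Pi_{\nu\mu}=\Big(1-\frac{x_\mu}{y_\nu}\Big)\prod_{\mu'\ne\mu}\frac{y_\nu-x_{\mu'}}{x_\mu-x_{\mu'}}\prod_{\nu'\ne\nu}\frac{x_\mu-y_{\nu'}}{y_\nu-y_{\nu'}} .
\end{equation}

\begin{lem}\label{cauchy}
The zero divisor of $\det\Pi$ on $\BC^{2n}$ is the union of the hyperplanes $a_\mu-b_\nu\in\BZ$. No nonzero linear combination of the entries of $\Pi$ is constant.
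\end{lem}

\begin{proof}
By Cauchy's determinant, $\det\Pi$ is a nonzero constant times $\prod_{\mu,\nu}(y_\nu-x_\mu)$, divided by $\prod y_\nu$ and by the Vandermonde determinants of $x$ and $y$. For the second assertion fix $\mu$ and $\nu$, and set the $x_{\mu'}$ $(\mu'\ne\mu)$ equal to the $y_{\nu'}$ $(\nu'\ne\nu)$ in some order. Then all the entries \eqref{Pi} vanish except $2\pi i\,\Pi_{\nu\mu}=1-x_\mu/y_\nu$, which is not constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
We first take $K=\BC(t)$. Suppose that the transcendence degree is too small, and pass to a minimal subfamily for which this happens. By Theorem \ref{thmA}, $h\ge2$. The projection of $W$ to any $h-1$ factors has maximal rank, so Corollary \ref{split} applies to $W$ and to $\theta^{-1}W$. In the coordinates $(a,b)$, the manifold $W$ is an open piece of an affine subspace with direction $T_a\oplus T_b$. At each of its points
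\begin{equation}\label{key}
T_b=\Pi\cL\,T_a,
\end{equation}
where $\Pi$ and $\cL$ are block diagonal and invertible.

Choose a nonzero linear form $\phi=(\phi_1,\dots,\phi_h)$ vanishing on $T_b$. By minimality every $\phi_j$ is nonzero. Also by minimality, there is an $\eta\in T_a$ with $\eta_1\ne0$ and $\eta_j=0$ for $1<j<h$. For any such $\eta$, \eqref{key} gives
\[
\phi_1\Pi^{(1)}\cL^{(1)}\eta_1+\phi_h\Pi^{(h)}\cL^{(h)}\eta_h=0\quad\text{on }W .
\]
The first term is not constant, by Lemma \ref{cauchy}. So the factors $1$ and $h$ are already dependent, which forces $h=2$, and moreover $\eta_2\ne0$. By symmetry $T_a$ is the graph of an isomorphism $\Lambda_a$, and by \eqref{key} $T_b$ is the graph of an isomorphism $\Lambda_b$. Denote the objects of the second factor by a hat. Then $\hat n=n$, the point $\hat a$ is an affine function of $a$, the point $\hat b$ is an affine function of $b$, and
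\begin{equation}\label{key2}
\Pi(\hat a,\hat b)\,\hat\cL\,\Lambda_a=\Lambda_b\,\Pi(a,b)\,\cL
\end{equation}
holds identically on $\BC^{2n}$.

Take determinants. By Lemma \ref{cauchy}, the affine map $(a,b)\mapsto(\hat a,\hat b)$ preserves the arrangement of the hyperplanes $a_\mu-b_\nu\in\BZ$. Hence each $\hat a_\mu-\hat b_\nu$ equals some $\pm(a_{\mu'}-b_{\nu'})$ plus an integer. After renumbering, this means
\[
\hat a_\mu\equiv\pm a_\mu+c,\qquad\hat b_\nu\equiv\pm b_\nu+c\pmod1,
\]
with one sign and one constant $c$. The vector $\cL^{-1}\mathbf k$ lies in $T_a$, and its entries in the two factors are $k/(mN)$ and $\hat k/(\hat m\hat N)$. These are positive, so the sign is $+$ and they are equal. Now $\Pi(\hat a,\hat b)=\Pi(a,b)$, and \eqref{key2} gives $\hat\cL=\cL$. Thus $\hat m=m$, $\hat N=N$ and $\hat k=k$.

The same argument for $\theta^{-1}W$ shows that the zeros of $\hat C$ and $\hat A$ are the translates of those of $C$ and $A$ by a common constant. This constant is congruent to $c$, because the zeros of $A$ vary independently. With $\varsigma=e^{-i\pi c}$ we therefore have
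\[
\hat A(\zeta)=A(\varsigma\zeta),\qquad\hat B(\zeta)=\varsigma^{-N}B(\varsigma\zeta),\qquad\hat C(\zeta)=\varsigma^{-N}C(\varsigma\zeta).
\]
At the zeros of $\hat A$ this gives $\hat\chi(\zeta)=-\hat B\hat C=\varsigma^{-2N}\chi(\varsigma\zeta)$. These zeros move, so the identity holds for all $\zeta$, and $\zeta=0$ gives $\varsigma^{2N}=1$. Write $\varsigma=e^{-i\pi j/N}$. Then $\hat G=\rho^jG$ on $W$, and Proposition \ref{inverse} gives $w^{(2)}=\rho^jw^{(1)}$. This contradicts the hypothesis.

Now let $K$ be arbitrary; we may assume that it is algebraically closed. Let $\mathcal X$ be the locus of $(w^{(1)},\dots,w^{(h)})$ over $K$. It is defined over a subfield of some finite transcendence degree $e$ over $\BC(t)$. For $p\ge1$, the derivation extends to the function field of the irreducible variety $\mathcal X^p$, and this field contains $ph$ primitive solutions. No two of them are related by a rotation, since solutions from different copies are transcendental and algebraically independent over $K$. By the first part,
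\[
p\,(2n^{(1)}+\dots+2n^{(h)})\le e+p\dim\mathcal X .
\]
Letting $p\to\infty$ completes the proof.
\end{proof}

\appendix
\section{Appendix}

\subsection{Exceptional parameters for small $l$}
For dominant $\alpha$, the system fails to be strongly minimal exactly when some $\alpha_j$ is zero, or when $\alpha$ has the period listed below.
\[
\begin{array}{c|c|c}
l&\text{period}&\text{subsystem}\\\hline
2,\,3,\,4,\,6&\text{none}&\\
5&\alpha_{j+3}=\alpha_j&P_{\rm IV}\\
7&\alpha_{j+4}=\alpha_j&P_{\rm V}\\
8&\alpha_{j+3}=\alpha_j&P_{\rm IV}\\
9&\alpha_{j+5}=\alpha_j&A^{(1)}_4
\end{array}
\]

\subsection{The space $\cM$ for small $l$}
Write $\chi=\sum\chi_j\zeta^{2j}$, and put $m=1$ for $l=2$ and $m=2$ for $l=3$. Then
\[
A=1+u\zeta^2,\qquad B=\zeta^m(v_1-i\zeta^2),\qquad C=\zeta^m(v_2-i\zeta^2).
\]
Eliminating the remaining coefficients from $\det G=\chi$, one recovers the cubic surfaces of $P_{\rm IV}$ and $P_{\rm V}$:
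\begin{align*}
l=2:&\qquad uv_1v_2-u^2+\chi_1u+i(v_1+v_2)=\chi_2,\\
l=3:&\qquad -iuv_1s-u^2+v_1^2+\chi_1u+i\chi_3v_1+s=\chi_2 .
\end{align*}
In both cases the field \eqref{X} is given by $Xu=0$, $Xv_1=uv_1+i$ and $Xv_2=-uv_2-i$.

\end{document}
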